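# Periodic Floer homology is the Floer homology of the symmetric product

Claude

*Autonomous unpublished manuscript*

**Abstract.** Salamon conjectured that the Seiberg–Witten Floer homology of a mapping torus is the fixed point Floer homology of an induced map on a symmetric product of the fiber. We prove this isomorphism over $\mathbb Z/2$ in the monotone case, whenever the symmetric product is weakly monotone. The main step identifies the symplectic side with periodic Floer homology. It extends to Floer theory the method by which Usher identified the Donaldson–Smith and Gromov invariants.

## 1. Introduction

Let $\phi$ be an area-preserving diffeomorphism of a closed connected surface $\Sigma$ of genus $g$. Let $t:Y\to S^1=\mathbb R/\mathbb Z$ be its mapping torus, with vertical tangent bundle $V$, fiber class $F$ and induced closed two-form $\omega$. Fix $\Gamma\in H_1(Y)$ of degree $d=\Gamma\cdot F\ge2$, and put
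$$c_\Gamma=c_1(V)+2PD(\Gamma),\qquad\text{so that}\qquad c_\Gamma(F)=2(d-g+1).$$
We call $\Gamma$ *monotone* if $[\omega]$ is a real multiple of $c_\Gamma$. This forces $d\neq g-1$. Write $\mathbb F=\mathbb Z/2$.

Three Floer theories are attached to these data: monopole Floer cohomology $HM$, periodic Floer homology $HP$, and the symplectic Floer homology $HF$ of the bundle $E\to S^1$ with fiber $\mathrm{Sym}^d\Sigma$. Salamon [Sa, Conjecture 10.1] conjectured that $HF\cong HM$. This is a Seiberg–Witten version of the Atiyah–Floer conjecture; see also [P1] and [P2, Conjecture 7.1].

### Previous results

* Salamon [Sa] proved the equality of Euler characteristics. Usher [U1] proved the numerical analogue for closed Lefschetz fibrations, equating the invariant of [DS] with Taubes's Gromov invariant.
* Usher [U2] showed that $HF$ is generated by fixed points of maps converging in $C^0$ to $\mathrm{Sym}^d\phi$. He proposed to prove $HF\cong HP$ by matching generators and flow lines, and described this as out of reach.
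* Lee and Taubes [LT] proved $HP\cong HM$. This addresses $d=1$, where $E=Y$.
* Lekili [Le] proved a Heegaard Floer analogue for extremal spin$^c$ structures on broken fibrations. For a fibration this is the case $d=0$.

I know of no earlier proof of the isomorphism for general monodromy in any degree $d\ge2$.

### New results

The terms below are defined in §2. Every Hamiltonian isotopy class contains a standard pair, and Salamon's vortex forms are adapted up to scale.

**Theorem A.** *Suppose $d\ge g$ or $2d\le g$. Let $(\phi,j)$ be a standard pair with $j$ generic, and let $\Omega$ be an adapted form on $E$. Then $CP(\phi,\Gamma,j)$ is a chain complex. It is chain homotopy equivalent to $CF(E,\Omega,\Gamma)$ over the Novikov completion $\Lambda$ of $\mathbb F[H_2(Y)]$, preserving relative gradings.*

No monotonicity is assumed here. For $d>g$, $CP$ is the usual twisted periodic Floer complex [EH]. The proof uses neither Seiberg–Witten theory nor obstruction bundle gluing.

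**Theorem B.** *Suppose $\Gamma$ is monotone, and $d\geq g$ or $2d<g$. For the vortex form $\Omega$ associated with $[\omega]$, there are isomorphisms of relatively graded vector spaces*
$$HF_*(E,\Omega,\Gamma;\mathbb F)\cong HP_*(\phi,\Gamma;\mathbb F)\cong HM^{-*}(Y,\mathfrak s_\Gamma,c_\pm;\mathbb F).$$
*Here $\mathfrak s_\Gamma$ is the spin$^c$ structure corresponding to $\Gamma$. The perturbation is positive monotone ($c_+$) if $d<g-1$ and negative monotone ($c_-$) if $d>g-1$.*

The second isomorphism is [LT, Theorem 1.1], reduced mod 2. The first is new. The symmetric product is weakly monotone exactly when $d\ge g-1$ or $2d<g$ [P1], so Theorem B covers every monotone class in that range. I do not treat integer coefficients, module or product structures, or the remaining degrees.

### Method

The idea of [U1] is to work with the nonsmooth almost complex structure on the symmetric product whose holomorphic sections are tautologically holomorphic curves. One makes it smooth where sheets collide by imposing integrability there, and then compares local counts with those of nearby smooth structures.

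In Floer theory the nonsmooth object is a connection $\mathbb X$ on $E$. We smooth it without requiring the result to be Hamiltonian. A holomorphic Lyapunov function removes the unwanted generators (§3). An averaged action restores the energy bounds (§4). A degree argument identifies the differentials (§5).

## 2. Definitions and quoted results

### 2.1. Periodic Floer homology

Let $R$ span $\ker\omega$, with $dt(R)=1$. A positively oriented complex structure $j$ on $V$ extends to $J$ on $\mathbb R_s\times Y$ by $J\partial_s=R$. The projection to the cylinder, with coordinate $z=s+it$, is holomorphic.

Call $(\phi,j)$ *standard* if $\phi$ is nondegenerate and each simple orbit $\gamma$ of period $k\le d$ has a neighborhood
$$N_\gamma=(\mathbb R\times D^2)/\big((t+k,w)\sim(t,\pm w)\big)$$
of the following form. The coordinate $w$ is holomorphic and Darboux on fibers, and the flow of $R$ is
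$$\dot w=2\pi i\theta w/k\quad(\text{elliptic: sign }+,\ \theta\notin\mathbb Q)\qquad\text{or}\qquad \dot w=\lambda\bar w\quad(\text{hyperbolic: }\lambda>0).$$
This is a form of the local linearity condition of [H1]. It is achieved by cutting off the higher order terms of generating functions at these finitely many orbits. We take the $N_\gamma$ small and disjoint.

An *orbit set* $\alpha=\{(\gamma_i,m_i)\}$ is a finite set of simple orbits with multiplicities, here always of total class $\Gamma$. It is *admissible* if hyperbolic orbits have multiplicity one. A relative class $Z$ from $\alpha$ (at $s=+\infty$) to $\beta$ has index
$$I(Z)=c_\tau(Z)+Q_\tau(Z)+\sum_{(\gamma,m)\in\alpha}\sum_{l=1}^mCZ_\tau(\gamma^l)-\sum_{(\gamma,m)\in\beta}\sum_{l=1}^mCZ_\tau(\gamma^l).$$
This index is additive, and $I(Z+W)=I(Z)+c_\Gamma(W)$ [H1, §1].

A *current* is a finite sum, with positive multiplicities, of somewhere injective asymptotically cylindrical $J$-curves. It is *fiber-free* if no component is a fiber.

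Fix $j$ on the $N_\gamma$. Call $j$ *generic* if:

* **(G1)** Somewhere injective curves of degree at most $d$, other than fibers, are Fredholm regular.
* **(G2)** If $2d\le g$, no divisor of degree $d$ on any fiber moves in a pencil. If $d=g$, no divisor cut out on a fiber by an orbit set moves in a pencil.

Condition (G1) is residual [H1, §9], [W, Theorem 8.1]. Indeed, a curve contained in $\mathbb R\times N_\gamma$ has zero $\omega$-area, so every nontrivial curve enters the region where $j$ may vary.

Condition (G2) is open and dense. It asks that a path avoid proper complex analytic subsets of a pointed Teichmüller space. Variations of $j$ off the $N_\gamma$ span its tangent space, because a nonzero meromorphic quadratic differential cannot vanish on an open set.

**Fact 1** (Hutchings's index inequality [H1], in the form of [H2, Proposition 3.7]). *Under (G1), a fiber-free current between arbitrary orbit sets has $I\ge0$, with equality only for unions of trivial cylinders. If $I=1$, it is a disjoint union $C\sqcup\mathcal T$. Here $C$ is embedded and regular of Fredholm index one, and $\mathcal T$ consists of trivial cylinders with multiplicities.*

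Let $\Lambda$ consist of the sums $\sum a_Ze^Z$, with $Z\in H_2(Y)$ and $a_Z\in\mathbb F$, having finitely many terms with $\omega(Z)\le A$ for each $A$. Reference paths identify relative classes with $H_2(Y)$. Let $CP$ be the free $\Lambda$-module on admissible orbit sets, with
$$\partial\alpha=\sum_{\beta}\sum_{I(Z)=1}\#\big(\mathcal M(\alpha,\beta,Z)/\mathbb R\big)\,e^Z\beta,$$
where $\mathcal M$ is the space of fiber-free currents. For $d\ge g$ each fiber adds at least $2$ to $I$, so all currents with $I=1$ are fiber-free.

### 2.2. The symmetric product

Let $\hat E$ be the $d$-fold fiber product of $Y$ over $S^1$, and let $q:\hat E\to E$ be its quotient by $S_d$. The power sums $p_l=\sum w_i^l$ of clusters of points, in fiberwise holomorphic coordinates, give $E$ a smooth structure and a fiberwise complex structure $\mathbb J$.

We use the classical facts $H^*(E;\mathbb R)=H^*(\hat E;\mathbb R)^{S_d}$ and $\pi_1(\mathrm{Sym}^d\Sigma)=H_1(\Sigma)$. By the latter, the sections of $E$ representing $\Gamma$ form one homotopy class. We consider only these sections. A loop $T$ of sections sweeps out a class $[T]\in H_2(Y)$, and a path sweeps out a relative class.

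A closed two-form $\Omega$ on $E$ is *adapted* if it is Kähler on fibers and $\int_T\Omega=\omega([T])$ for every loop $T$ of sections.

The vortex forms are examples. For $b\in H^2(Y;\mathbb R)$ with $b(F)>2\pi d$, the vortex form has class $2\pi(b^{[1]}-\pi 1^{[2]})$, and its Floer homology depends only on $b$ and $\Gamma$ [P1, Theorem 1 and §1.3]. Here $x^{[k]}$ is the fiber integral of $x$ times the $k$th power of the universal divisor class. On $T$, the classes $b^{[1]}$ and $1^{[2]}$ take the values $b([T])$ and $2\Gamma\cdot[T]$. Thus $b=[\omega]+2\pi PD(\Gamma)$ gives $2\pi$ times an adapted form. This is the vortex form *associated with* $[\omega]$. Similarly, $2c_1(T^vE)=c_1(V)^{[1]}+1^{[2]}$ takes the value $c_\Gamma([T])$.

A *connection* is a continuous vector field $X$ on $E$ with $dt(X)=1$. Its *orbits* are the sections tangent to it. An *$X$-solution* is a $W^{1,p}_{loc}$ map, $p>2$, with $u(s,t)\in E_t$ and
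$$\partial_su+\mathbb J(\partial_tu-X(u))=0.\tag{1}$$
Its energy is $\int|\partial_su|^2$. A *trajectory* is a solution on $\mathbb R\times S^1$ converging uniformly to orbits at both ends.

The kernel of $\Omega$ defines a connection $X_\Omega$. After a generic Hamiltonian perturbation of $\Omega$, its orbits are nondegenerate and its trajectories are regular [FHS]. Counting them defines $CF(E,\Omega,\Gamma)$ over $\Lambda$, as in [HS].

Holomorphic spheres lie in linear systems, so there are none if $2d\le g$. If $d\ge g$, their Chern numbers are positive multiples of $d-g+1$. If $d=g$, we choose the orbits to miss the spheres, which fill a set of real codimension two.

**Fact 2** (Gromov compactness for continuous structures [IS], applied to graphs). *Let $X_n\to X$ uniformly, and let $u_n$ be $X_n$-solutions of locally bounded energy. A subsequence converges to an $X$-solution in $W^{1,p}_{loc}$, for all $p<\infty$, off a discrete set. At each exceptional point a tree of holomorphic spheres in a fiber bubbles off, and no homology is lost.*

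## 3. The tautological connection

The diagonal vector field $\hat R=(R,\dots,R)$ descends to a continuous connection $\mathbb X$, with $\mathbb X\circ q=dq(\hat R)$. The next lemma is the tautological correspondence of [U1]; see also [ST]. We give a proof that includes the ends.

**Lemma 1.** *Locally over the cylinder, $\mathbb X$-solutions correspond bijectively to fiber-free $J$-holomorphic cycles of degree $d$. Orbits correspond to orbit sets, and trajectories to fiber-free currents.*

*Proof.* Write $\bar\partial=\partial_s+i\partial_t$, and write the flow of $R$ locally as $\dot w=B(t,w)$. A graph is holomorphic when $\bar\partial w=iB(t,w)$.

A fiber-free cycle is a branched cover of the base. It therefore gives a continuous section solving (1) off a discrete set. The section has bounded $\bar\partial$, so it is a $W^{1,p}_{loc}$ solution across that set.

Conversely, take a solution over a small disc and one cluster $w_1,\dots,w_m$ of its points. Let $N$ be the maximum, over the disc, of the number of ordered pairs with $w_i\ne w_k$. Let $h$ be the $N$th elementary symmetric function of the differences $w_i-w_k$, $i\neq k$. It is a polynomial in the power sums, and $h(u)\not\equiv0$.

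At each point of the disc, at most one of the products making up $h$ is nonzero. Since $B$ is Lipschitz, the product rule gives
$$|\bar\partial h(u)|=|(\mathbb Xh)(u)|\le C|h(u)|.$$
By the similarity principle, the zeros of $h(u)$ are isolated.

Off these zeros the number of unequal pairs is maximal, so multiplicities are locally constant. Each distinct point is the mean of its own cluster, and hence solves $\bar\partial w=iB$. Near a zero $z_0$, the sheets become single-valued continuous functions of $\zeta$, where $z-z_0=\zeta^k$. Their singularities are removable. This gives the cycle. If $\partial_su=0$, the cycle consists of trivial cylinders.

On an end of a trajectory, define $h$ using the pairs within all clusters of the limiting orbit set. The same inequality holds. Solve $\bar\partial f=\bar\partial h(u)/h(u)$ with $|f|\le C(1+|s|)$. To do so, integrate the $t$-mean in $s$ and convolve the remainder with the exponentially decaying Green's kernel. Then $e^{-f}h(u)$ is holomorphic of at most exponential growth, so it is meromorphic at the puncture. It has finitely many zeros there, and the curve has finite type. ∎

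Choose small disjoint compact tubular neighborhoods $U_\alpha\subset E$ of the orbit sets, inside the power sum charts defined by the $N_\gamma$.

If $\alpha$ is admissible, then near $U_\alpha$ the flow of $\mathbb X$ is
$$\dot p_l=2\pi i\,l\theta\,p_l/k\quad\text{(elliptic clusters)},\qquad \dot p_1=\lambda\bar p_1\quad\text{(hyperbolic points)}.\tag{2}$$
It is linear, nondegenerate, and Hamiltonian for the flat Kähler form.

If $\alpha$ is inadmissible, choose a hyperbolic orbit $\gamma$ of multiplicity at least two. Let $f_\alpha=\sum w_i^2$, summed over the points in $N_\gamma$. This function is well defined near $U_\alpha$. It is a fiberwise holomorphic submersion, because $p_2$ is a coordinate. Moreover,
$$\mathbb Xf_\alpha=2\lambda\sum|w_i|^2\ge0.$$
Usher [U2, §1.4] observed that a doubled hyperbolic fixed point can be perturbed away. The function $f_\alpha$ achieves this for all multiplicities, and it also controls trajectories.

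**Lemma 2.** *There are smooth connections $X_n\to\mathbb X$, converging uniformly, such that:*

1. *$X_n=\mathbb X$ on $U_\alpha$ for admissible $\alpha$.*
2. *For inadmissible $\alpha$, an $X_n$-solution $[a,b]\times S^1\to U_\alpha$ has $b-a\le L_n$, for a constant $L_n$.*
3. *The orbits of $X_n$ are exactly the admissible orbit sets.*
4. *All $X_n$-trajectories are regular.*

*Proof.* Near each inadmissible $U_\alpha$, add to $\mathbb X$ a small positive multiple of a vertical field $W$ with $Wf_\alpha=1$. Then approximate by a smooth connection satisfying item 1, so closely that $\operatorname{Re}X_nf_\alpha>0$ on $U_\alpha$. Equation (1) gives
$$\frac d{ds}\int_{S^1}\operatorname{Im}f_\alpha(u)\,dt=\int_{S^1}\operatorname{Re}(X_nf_\alpha)(u)\,dt\ge\min_{U_\alpha}\operatorname{Re}X_nf_\alpha>0.$$
This proves item 2.

By Arzelà–Ascoli and Lemma 1, for large $n$ every orbit of $X_n$ lies in some $U_\alpha$. Items 1 and 2 then give item 3.

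The linear equation given by (2) has no nonzero bounded solution on the cylinder. So every nonstationary trajectory leaves the admissible $U_\alpha$. Outside them it has a point with $\partial_su\ne0$ and $u(s,t)\notin u(\mathbb R\setminus\{s\},t)$ [FHS, §4]; that argument uses only unique continuation. We may vary $X_n$ arbitrarily there, so the universal linearized operator is onto. Sard–Smale gives item 4 after an arbitrarily small perturbation. ∎

The $X_n$ need not be Hamiltonian. Fredholm theory, gluing, and compactness under an energy bound require that property only near the orbits, where (2) supplies it. The energy bound itself is proved in §4.

**Lemma 3.** *For a path of sections of class $Z$ between admissible orbit sets $\alpha,\beta$, the linearization of (1) has Fredholm index $I(Z)$.*

*Proof.* Put $K=(\det T^vE)^{\otimes2}$. Choose fiber coordinates along the orbits, inducing trivializations $\tau$. Their power sums trivialize $K$ over $U_\alpha$ and $U_\beta$.

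The Conley–Zehnder index $\mu$ depends only on the induced trivialization of $K$. Extend it to all trivializations of $K$ by the usual change-of-trivialization rule. Riemann–Roch then gives
$$\operatorname{ind}=c_1^\tau(u^*K)+\mu(\alpha)-\mu(\beta).$$

Truncate $u$ and make it transverse to the strata of the diagonal. It then describes an embedded surface $S$, with braided boundary of total writhe $w_\tau$. Let $\varrho$ be the signed number of its branch points, locally modeled on $w^2=z$ or $w^2=\bar z$.

The projection $V\to N_S$ to the normal bundle vanishes exactly at those points, with the same signs. By the relative adjunction formula [H1, §3],
$$c_\tau+\varrho=c_1^\tau(N_S)=Q_\tau+w_\tau.$$
The map $(\det dq)^2:\bigotimes_i V_{w_i}^{\otimes 2}\to K$ is, up to a constant, the product of the discriminants of the clusters. It has $\varrho$ zeros and boundary winding $w_\tau$. Hence
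$$\varrho=c_1^\tau(u^*K)-2c_\tau+w_\tau.$$
Together these give $c_1^\tau(u^*K)=c_\tau+Q_\tau$.

By (2), the asymptotic operator at $\alpha$ is a direct sum over $(\gamma,m)\in\alpha$ and $1\le l\le m$. Each summand is the pushforward, under the $k$-fold cover $\gamma\to S^1$, of a rank one operator of index $CZ_\tau(\gamma^l)$.

It remains to see that pushforward preserves $\mu$. It preserves spectral flow, so it suffices to check a rotation through $2\pi\theta$ with $0<\theta<1$, which has index $1$. The pushforward rotates $K$ by $2\theta$ turns and has eigenvalues $e^{2\pi i(r+\theta)/k}$, $0\le r<k$. Its index is therefore
$$2\theta+\sum_{r=0}^{k-1}\Big(1-\frac{2(r+\theta)}k\Big)=1.\qquad ∎$$

## 4. Energy estimates

Let $\hat\omega$ be the sum of the $d$ pullbacks of $\omega$ to $\hat E$. On fibers, write $d^cP=-dP\circ j$.

**Lemma 4.** *There are an adapted form $\Omega_0$ and continuous functions $P,G$ on $E$ with the following property. For an $\mathbb X$-solution $u$ with cycle $\mathcal C$, and a compactly supported smooth $\chi(s)$,*
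$$\int_{\mathcal C}\chi\,\omega=\int\chi\,u^*\Omega_0+\int\big(\chi''P(u)-\chi'G(u)\big)\,ds\,dt.\tag{3}$$

*Proof.* The class $[\hat\omega]$ descends to $E$. On a fiber it is a positive multiple of the class of the ample divisor $x+\mathrm{Sym}^{d-1}\Sigma$. Choose Kähler forms in this class, smoothly in $t$. Correcting a global representative by an exact form gives a closed form $\Omega_0$ with these restrictions. Then $\hat\omega-q^*\Omega_0=d\vartheta$ for a symmetric one-form $\vartheta$.

The $dd^c$-lemma gives a smooth symmetric $P$ on $\hat E$ such that $\vartheta-d^cP$ is closed on each fiber. On the fiber over $t$ it equals $q^*h_t+df_t$, with $h_t$ closed and $f_t$ symmetric, both smooth in $t$. Extend $h_t$ to a one-form $h$ on $E$. Replace $\Omega_0$ by $\Omega_0+dh$, and $\vartheta$ by $\vartheta-q^*h-df$. Now $\vartheta=d^cP$ on fibers.

Put $G=\vartheta(\hat R)$. Both $P$ and $G$ descend continuously to $E$. Off a discrete set, $u$ has local lifts $\hat u$ satisfying $\partial_t\hat u=\hat R+j\partial_s\hat u$. Thus
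$$\vartheta(\partial_t\hat u)=G(u)+\partial_sP(u).$$
Two integrations by parts give (3). Small circles around the exceptional points contribute nothing in the limit, since the sheets are smooth in a root of $z-z_0$. The same application of Stokes's theorem to a generic loop of sections shows that $\Omega_0$ is adapted. ∎

Use the fiber metric of $\Omega_0$. For any uniformly bounded family of connections, possibly depending on $s$, solutions satisfy
$$\Omega_0(\partial_su,\partial_tu)\ge\tfrac12|\partial_su|^2-C_0.\tag{4}$$

Fix a smooth function $\rho$ that is $0$ on $(-\infty,0]$, is $1$ on $[1,\infty)$, and increases strictly in between. Put
$$\chi_{a,b}(s)=\rho(s-a)-\rho(s-b).$$
For a solution $u$ of any connection on $[a,b+1]\times S^1$, let $\mathcal E_u(a,b)$ be the right side of (3) with $\chi=\chi_{a,b}$. This quantity is additive under subdivision of $[a,b]$. It differs from $\int\chi_{a,b}u^*\Omega_0$ by a uniformly bounded amount.

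**Lemma 5.** *Fix $a<b$. Let $u_n$ be solutions for connections converging uniformly to $\mathbb X$. Then $\liminf\mathcal E_{u_n}(a,b)\ge0$. If $\limsup\mathcal E_{u_n}(a,b)\le0$, a subsequence converges to an orbit set in $W^{1,p}_{loc}((a,b+1)\times S^1)$.*

*Proof.* We may assume that $\mathcal E_{u_n}(a,b)$ is bounded above. By (4), Fact 2 applies on the open cylinder. Let $\mathcal C$ be the limiting cycle. The measures $u_n^*\Omega_0+C_0\,ds\,dt$ are nonnegative, and the terms involving $P,G$ converge by dominated convergence. Therefore
$$\liminf\mathcal E_{u_n}(a,b)\ge\int_{\mathcal C}\chi_{a,b}\,\omega+\sum_z\chi_{a,b}(z)\,\Omega_0(\text{bubbles at }z).$$
Here we applied (3) to $\chi_{a+\epsilon,b-\epsilon}$ and let $\epsilon\downarrow0$. The right side is nonnegative. If it vanishes, there are no bubbles and $\mathcal C$ consists of trivial cylinders. ∎

For an integer $k$, call $\mathcal E_k=\mathcal E_u(k,k+1)$ the *action of step $k$*. By (4),
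$$\int\chi_{k,k+1}|\partial_su|^2\le2\mathcal E_k+C.\tag{5}$$

By Lemma 5 there is $\delta>0$ such that, for all connections sufficiently close to $\mathbb X$,
$$\mathcal E_k<\delta\quad\Longrightarrow\quad u\big([k+\tfrac14,k+\tfrac74]\times S^1\big)\subset U_\alpha\ \text{ for some }\alpha.$$
Call a step *quiet* if $\mathcal E_k<\delta$, and *loud* otherwise. Consecutive quiet steps have the same $\alpha$, because their intervals overlap.

**Lemma 6.** *For all connections sufficiently close to $\mathbb X$, all solutions, and all integers $a<b$,*
$$\mathcal E_u(a,b)\ge\frac34\sum_{\substack{a\le k<b\\ k\text{ loud}}}\mathcal E_k-\frac\delta4.\tag{6}$$
*For $X_n$-solutions with $n$ large, there is also a constant $C_n$ with*
$$\int\chi_{a,b}|\partial_su|^2\le C_n\big(\mathcal E_u(a,b)+\delta\big).\tag{7}$$

*Proof.* We first claim that every run $k,\dots,l-1$ of quiet steps has $\mathcal E_u(k,l)\ge-\delta/4$.

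Otherwise, take counterexamples for connections converging to $\mathbb X$. Discard steps of nonnegative action from both ends of each run. The first and last steps now have negative action. By Lemma 5, along a subsequence both converge, after translation, to the orbit set $\alpha$ of the run. Write
$$\mathcal E_u(k,l)=\mathcal E_u(k,k+\tfrac12)+\mathcal E_u(k+\tfrac12,l-\tfrac12)+\mathcal E_u(l-\tfrac12,l).$$
The outer terms have nonnegative lower limit, by Lemma 5.

On $U_\alpha$ write $\Omega_0=d\vartheta_\alpha$. The middle term is $\mathcal B(l-\frac12)-\mathcal B(k+\frac12)$, where
$$\mathcal B(r)=\int\Big(\rho'(s-r)\big(\vartheta_\alpha(\partial_tu)+G(u)\big)-\rho''(s-r)P(u)\Big)ds\,dt.$$
Both values of $\mathcal B$ converge to its value on $\alpha$. So the middle term tends to zero, a contradiction. This proves the claim.

If there are $N$ loud steps, there are at most $N+1$ maximal quiet runs. Each loud step has action at least $\delta$, so (6) follows.

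By (5) and (6), the loud steps have total energy at most $C(\mathcal E_u(a,b)+\delta)$. For (7) it remains to bound the energy of each quiet run by a constant depending only on $n$.

Near an inadmissible $\alpha$, the run has bounded length by Lemma 2, and (5) applies. Near an admissible $\alpha$, use (5) on the first and last steps. In between, the equation is the linear gradient flow given by (2). Its flat energy is a difference of two quadratic actions, each bounded by interior estimates. ∎

We need a similar estimate for $X_\Omega$, measured with the same form $\Omega_0$.

**Lemma 7.** *There are $c,C>0$ such that all $X_\Omega$-solutions satisfy*
$$\int\chi_{a,b}\,u^*\Omega_0\ge c\int\chi_{a,b}|\partial_su|^2-C.$$

*Proof.* The form $\sigma=\Omega-\Omega_0$ integrates to zero over loops of sections. Integrating it along paths from a base section $x_0$ therefore defines a function $\mathcal A$ on sections. We claim that
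$$|\mathcal A(x)|\le C\big(1+\|\dot x\|_{L^2}^2\big).\tag{8}$$

Let $H\to S^1$ be the flat bundle with fiber $H_1(\Sigma;\mathbb R)$. The Abel–Jacobi map based at $x_0$ is a map $AJ:E\to H/H_{\mathbb Z}$ to an aspherical manifold, and it is an isomorphism on $\pi_1$. The form $\sigma$ vanishes on $\pi_2(E)$, as one sees by attaching a sphere to a constant loop. Hence $\sigma=AJ^*\sigma'+d\eta$ with $\sigma'$ closed.

Fiberwise radial contraction gives the lift of $\sigma'$ to $H$ a primitive $\eta'$ of size $O(|v|)$ in flat coordinates. Up to a constant,
$$\mathcal A(x)=\int v^*\eta'+\int x^*\eta,$$
where $v$ is the lift of $AJ(x)$ determined by a path from $x_0$.

We may add any parallel integral section to $v$ by changing that path. Indeed, a monodromy-invariant element of $\pi_1(\mathrm{Sym}^d\Sigma)$ is realized by a loop of sections. Now $|(1-\phi_*)v(0)|\le C\|\nabla v\|_{L^2}$, and $\ker(1-\phi_*)$ is spanned by integral vectors. So we can arrange $\|v\|_\infty\le C(1+\|\nabla v\|_{L^2})$. Since $|\nabla v|\le C|\dot x|$, this proves (8).

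Fix a large integer $L$. If $b-a\le2L+2$, the lemma follows from (4). Otherwise put $\chi=\chi_{a,b}$ and
$$\psi=\frac1L\sum_{r=1}^L\chi_{a+r,b-r}.$$
Then $0\le\psi\le\chi$, $|\psi'|\le C\chi/L$, and $\int|\psi'|\,ds=2$. Also $\chi-\psi$ is supported in intervals of total length $2L+2$.

Since $\Omega(\partial_su,\partial_tu)\ge c_1|\partial_su|^2$, estimate (8) gives
$$\int\psi\,u^*\Omega_0=\int\psi\,u^*\Omega+\int\psi'\mathcal A(u(s))\,ds\ge c_1\int\psi|\partial_su|^2-\frac CL\int\chi|\partial_su|^2-C.$$
Add (4) weighted by $\chi-\psi$, and take $L$ large. ∎

## 5. The differentials agree

Fix admissible $\alpha,\beta$ and a class $Z$ with $I(Z)=1$. Fix $p$ with
$$2<p<\frac{2d}{d-1}.$$

**Lemma 8.** *Let $u_n$ be $X_n$-trajectories of class $Z$. After translation, a subsequence converges in $W^{1,p}$ on the whole cylinder to an $\mathbb X$-trajectory of class $Z$. The same holds for sequences of $\mathbb X$-trajectories.*

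*Proof.* The total action depends only on $Z$. By (5) and (6), the number of loud steps and the energy of every step are uniformly bounded. Pass to a subsequence and group the loud steps into clusters of bounded diameter whose mutual distances diverge.

Translate each cluster to the origin and apply Fact 2. This gives $\mathbb X$-solutions $v_1,\dots,v_m$, possibly with bubbles. Each $v_i$ has finite $\omega$-area, so by Lemma 5 it is a trajectory. Between clusters, $u_n$ stays in a single $U_{\alpha'}$, which retracts to a circle and contains no holomorphic spheres. Hence the limits of consecutive $v_i$ match, and
$$Z=\sum[v_i]+kF.$$
Here $k\,\omega(F)$ is the total $\Omega_0$-area of the bubbles. Therefore
$$1=\sum I([v_i])+2k(d-g+1).$$

If $2d\le g$, there are no spheres. If $d\ge g$, Fact 1 forces $k=0$. So there are no bubbles in either case. Each $v_i$ then inherits a step of action at least $\delta$ and is nonstationary. Fact 1 gives $m=1$.

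Outside a fixed compact set, $u_n$ and $v_1$ now solve the same linear equation, given by (2). Exponential decay upgrades local convergence to convergence in $W^{1,p}$. ∎

Let $u$ be an $\mathbb X$-trajectory of class $Z$, with current $C\sqcup\mathcal T$ as in Fact 1.

Choose a smooth section $u_0$ uniformly close to $u$ and equal to $\alpha,\beta$ on the ends. Choose holomorphic charts on the fibers, centered at $u_0(z)$, with values in $u_0^*T^vE$ and depending smoothly on $z$. They can be built by patching charts with derivative the identity, using a partition of unity in the center point. On the ends, use the power sum charts.

In these charts (1) is semilinear:
$$\mathcal F_X(\xi):=\bar\partial(u+\xi)+N_X(z,u+\xi)=0.$$
We have $|N_X-N_{X'}|\le C\|X-X'\|_{C^0}$. For large $|s|$ and small $\xi$, the term $N_X$ is linear, and it is the same for $\mathbb X$ and all $X_n$.

**Lemma 9.** *The map $\mathcal F_{\mathbb X}:W^{1,p}\to L^p$ is Fréchet differentiable at $0$. Its derivative $D$ is surjective, with one-dimensional kernel.*

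*Proof.* Let $\Delta$ be the finite set of branch values of $C$. For $z\notin\Delta$, the only multiple points of $u(z)$ lie on elliptic orbits, where $R$ is fiberwise holomorphic. So $\mathbb X$ is smooth near $u(z)$. Let $A(z)$ be the derivative of $N_{\mathbb X}(z,\cdot)$ there.

*Differentiability.* Near a branch point of order $m\le d$, parametrize $C$ by $z-z_0=\zeta^m$ and $w=w(\zeta)$, with $w(0)=0$. Since $C$ is embedded, $dw(0)$ is invertible. So the $m$ points over $z$ have size $O(|\zeta|)$ and are separated by at least $c|\zeta|$.

We claim that changing the coefficients of their monic polynomial by $\xi$ moves these points by at most $C|\xi||\zeta|^{1-m}$. If $|\xi|\le c'|\zeta|^m$ with $c'$ small, this follows from Rouché's theorem on circles of that radius. Otherwise, all old and new roots have size $O(|\xi|^{1/m})$, which gives the same bound.

The components of $\mathbb X$ are Lipschitz functions of the roots. Hence, near $\Delta$,
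$$|N_{\mathbb X}(z,u+\xi)-N_{\mathbb X}(z,u)|\le C|\xi|\operatorname{dist}(z,\Delta)^{-1+1/d}.$$
The last factor is locally in $L^p$, by the choice of $p$. Thus $A\in L^p_{loc}$. By dominated convergence, the compactly supported functions
$$z\longmapsto\sup_{0<|\xi|\le r}\frac{|N_{\mathbb X}(z,u+\xi)-N_{\mathbb X}(z,u)-A\xi|}{|\xi|}$$
tend to zero in $L^p$ as $r\to0$. Since $W^{1,p}\subset C^0$, this proves differentiability, with $D=\bar\partial+A$.

The operator $D$ is a compact perturbation of a smooth operator with the same ends. By Lemma 3 it has index one.

*Surjectivity.* Off $\Delta$, addition of divisors splits $D$ into two parts. The first is the pushforward of the normal operator of $C$, under the isomorphism $V\cong N_C$. That normal operator is surjective, by Fact 1. The second is the translation-invariant operator along $\mathcal T$, which is invertible by (2).

Let $\eta$ be smooth and compactly supported away from $\Delta$. Solve the two equations separately. Then push the solutions forward by the derivative of the addition map, which is smooth. This gives an exponentially decaying $\xi$ with $D\xi=\eta$ off $\Delta$.

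The map $V\to N_C$ has size comparable to $|\zeta|^{m-1}$ at a branch point. So $|\xi|\le C\operatorname{dist}(z,\Delta)^{-1+1/d}$ near $\Delta$, and $\xi\in L^p$. Since $p>2$, the equation $\bar\partial\xi=\eta-A\xi$ holds distributionally across $\Delta$.

If $\xi\in L^r_{loc}$, elliptic regularity and Sobolev embedding improve $1/r$ by $\frac12-\frac1p$. Iterating shows that $\xi$ is bounded, and then that $\xi\in W^{1,p}$. So the closed range of $D$ contains a dense set. ∎

**Proposition 10.** *The set $\mathcal M(\alpha,\beta,Z)/\mathbb R$ is finite. For large $n$, its cardinality agrees mod 2 with the number of $X_n$-trajectories of class $Z$ modulo translation.*

*Proof.* Fix $u$ as above. Let $\ell$ be pairing with a smooth compactly supported section, chosen to be nonzero both on $\ker D$ and on $\partial_su$. Then $\mathcal L=(D,\ell)$ is invertible. Put
$$\mathcal G_X=\mathcal L^{-1}(\mathcal F_X,\ell).$$

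The difference $\mathcal F_X(\xi)-D\xi$ is supported in a fixed compact set, and it depends continuously on $\xi$ in the $C^0$ norm there. So $\mathcal G_X$ is the identity plus a compact map. By Lemma 9, on a sufficiently small ball,
$$\|\mathcal G_{\mathbb X}(\xi)-\xi\|\le\tfrac14\|\xi\|,\qquad\|\mathcal G_{X_n}(\xi)-\xi\|\le\tfrac14\|\xi\|+o(1).$$

Thus $0$ is the only zero of $\mathcal G_{\mathbb X}$ in the ball. For large $n$, the map $\mathcal G_{X_n}$ has Leray–Schauder degree one there, and its zeros tend to $0$. Each zero is a regular trajectory $u_n$ with kernel spanned by $\partial_su_n$, and $\ell(\partial_su_n)\to\ell(\partial_su)\ne0$. So the zeros are nondegenerate, and their number is odd.

Suppose $u_n\to u$. Evaluate $\ell$ on the translate of $u_n$ by $r$. As functions of $r$ on a fixed small interval, these converge in $C^1$ to a function with a simple zero at $0$. So exactly one small translate of $u_n$ satisfies $\ell=0$.

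If two zeros of $\mathcal G_{X_n}$ differ by a translation $r_n$, then $r_n\to0$, because both converge to the nonstationary trajectory $u$. Hence they coincide for large $n$.

It follows that $u$ is isolated modulo translation, and that an odd number of $X_n$-trajectories, modulo translation, lie near it. Lemma 8 gives finiteness, and shows that these account for all $X_n$-trajectories when $n$ is large. ∎

## 6. Proof of Theorem A

For each large $n$, choose generic $s$-dependent connections interpolating from $X_\Omega$ to $X_n$ and back. Choose also the usual one-parameter families joining their concatenations to the constant connections. We arrange that all these connections are bounded in $C^0$, uniformly in $n$. Outside at most two transition intervals of bounded length, each is locally constant in $s$ and equal to $X_\Omega$ or $X_n$.

Let $u$ be a trajectory for any of these data, including the constant ones. Since $\Omega_0$ is adapted, $\int u^*\Omega_0-\omega([u])$ depends only on the two limiting orbits. There are finitely many such orbits, and they are independent of $n$.

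Partition unity on the $s$-line by functions $\chi_{a,b}$, allowing infinite endpoints by passing to the limit. Apply (4) on the transitions, Lemma 7 on the $X_\Omega$ intervals, and Lemma 6 on the $X_n$ intervals. This has two consequences.

**(a) For fixed $n$, an upper bound on $\omega([u])$ bounds the energy of $u$.** This is immediate from (4), (7) and Lemma 7.

**(b) For each $A$, only finitely many classes with $\omega([u])\le A$ occur, for all $n$ together.**

To see this, note that the estimates bound the following, independently of $n$: the energy of every step, the number of loud steps, and the total energy outside the $X_n$ intervals. On the $X_\Omega$ intervals, a step of small energy lies near an orbit. So all but boundedly many steps belong to boundedly many runs, each inside one of finitely many fixed tubular neighborhoods of circles.

Any closed two-form $\sigma$ on $E$ is exact on those neighborhoods. By Stokes's theorem, its integral over a run is controlled by the energy of the first two and last two steps. Hence $\int u^*\sigma$ is bounded independently of $n$. As in Lemma 4, every class in $H^2(Y;\mathbb R)$ is evaluated on loops of sections by such a form $\sigma$. This proves (b).

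By (a), standard Floer compactness and gluing apply for fixed $n$. There are no spheres when $2d\le g$. When $d\ge g$, a bubble lowers the index by at least two. In the moduli spaces of dimension at most one that we use, the only possible bubbling is therefore a sphere of Chern number one attached to a stationary trajectory. This requires $d=g$, and it is excluded by (G2) and the choice of $\Omega$.

We obtain differentials $\partial_n$ on the module $CP$, and chain maps
$$\Phi_n:(CP,\partial_n)\to CF,\qquad\Psi_n:CF\to(CP,\partial_n).$$
We also obtain chain homotopies $K_n,K_n'$ with
$$\Psi_n\Phi_n+1=\partial_nK_n+K_n\partial_n,\qquad\Phi_n\Psi_n+1=\partial_{CF}K_n'+K_n'\partial_{CF}.$$
By Lemma 3, the chain maps preserve the relative gradings.

By (b), all matrix entries of all these maps are supported in one set $S\subset H_2(Y)$, with $S\cap\{\omega\le A\}$ finite for every $A$. Since $\mathbb F$ is finite, along a diagonal subsequence every coefficient of every entry is eventually constant. The limits are matrices over $\Lambda$.

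Each coefficient of a product depends on only finitely many coefficients indexed by $S$. So all the identities, including $\partial_n^2=0$, pass to the limit. By Lemma 3 and Proposition 10, the limit of $\partial_n$ is $\partial$. ∎

## 7. Proof of Theorem B

Both $HF$ and $HM$ are unchanged by a Hamiltonian isotopy of $\phi$ and by a change of $j$. So we may take $(\phi,j)$ standard and generic. By monotonicity, the index of a trajectory with given ends determines $\omega([u])$. All matrix entries in §6 are therefore finite sums, and we may set $e^Z=1$.

It remains to compare $\partial$ with the differential of Lee and Taubes. They use a generic translation-invariant almost complex structure that sends $\partial_s$ to $R$, is tamed by $ds\wedge dt+\omega$, and preserves $V$ along the relevant orbits [LT, §1.1]. It need not preserve $V$ elsewhere. We construct such structures $J_n\to J$ whose differentials eventually equal $\partial$.

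If $d\ge g$, take any generic sequence $J_n\to J$ in $C^\infty$. If $2d<g$, we must choose the sequence so that fibers cannot split off.

### 7.1. Excluding fibers when $2d<g$

For an effective divisor $\mathsf D$ of degree $d$ on a fiber $\Sigma_t$, let
$$W_{\mathsf D}\subset H^{0,1}(\Sigma_t)$$
be the annihilator of the holomorphic one-forms vanishing on $\mathsf D$. By (G2) and Riemann–Roch, it has complex dimension $d$.

These spaces form a manifold of real dimension $4d+1$. It maps to the total space of the bundle $H^{0,1}\to S^1$, which has dimension $2g+1\ge4d+3$. A generic section misses the image.

Choose fiberwise $(0,1)$-forms $a_t$ representing such a section and supported off the $N_\gamma$. This is possible because a nonzero holomorphic one-form cannot vanish on an open set. Thus
$$[a_t]\notin W_{\mathsf D}\quad\text{for all }t\text{ and all effective }\mathsf D\text{ of degree at most }d.\tag{9}$$

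In the splitting $\langle\partial_s,R\rangle\oplus V=\mathbb C\oplus V$, choose generic structures
$$J_n=\begin{pmatrix}i&\epsilon_na^{(n)}\\0&j_n\end{pmatrix},\qquad\epsilon_n\downarrow0,\quad a^{(n)}\to a,\quad j_n\to j.$$
The form $\omega$ is nonnegative on $J_n$-curves. We use Gromov compactness for holomorphic cycles of locally bounded area, which needs no genus bound [T, Proposition 3.3].

**Lemma 11.** *A limit of $J_n$-currents $\mathcal C_n$ of degree $d$ and bounded $\omega$-area is fiber-free.*

*Proof.* Suppose the limit contains a fiber. Let $m_n(r)$ be the supremum of the $\omega$-area of $\mathcal C_n$ over open discs of radius $r$ in the base. Let $r_n$ be the least number of the form $2^k\epsilon_n$, $k\ge0$, with $m_n(r_n)\ge\omega(F)/2$. Then $r_n\to0$.

Choose discs of radius $r_n$ over which the area is at least $\omega(F)/3$. Trivialize by $\partial_s$ and $R$, and rescale the base by $r_n^{-1}$ about their centers. Along a subsequence, the structures converge on $\mathbb C\times\Sigma$ to
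$$J_\infty=\begin{pmatrix}i&\kappa a_{t_0}\\0&j_{t_0}\end{pmatrix},\qquad\kappa=\lim\epsilon_n/r_n\in[0,1].$$

For a fixed large $M$, the form $dx\wedge dy+M\omega$ tames the rescaled structures uniformly. The currents have degree $d$, so their area over a disc of radius $r$ is $O(1+r^2)$. They converge to a cycle $\mathcal C_\infty$ of degree $d$, with quadratic area growth and positive $\omega$-area.

If $\kappa=0$, then $r_n>\epsilon_n$ for large $n$, so $m_n(r_n/2)<\omega(F)/2$. In that case $\mathcal C_\infty$ contains no fiber $\{z\}\times\Sigma$.

The structure $J_\infty$ is integrable. Local holomorphic coordinates are $(z-f(w),w)$, where $(df)^{0,1}=\frac i2\kappa a_{t_0}$. So $\mathbb C\times\Sigma$ is an affine line bundle over $\Sigma$. Add a section at infinity to obtain a ruled surface. Quadratic area growth gives $\mathcal C_\infty$ finite area in this surface. By Bishop's theorem [B], its closure is analytic.

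Choose a component $C'$ of positive $\omega$-area. It has degree $k\ge1$ over $\Sigma$ and degree $d'\le d$ over $\mathbb C$.

If $\kappa=0$, then $C'$ dominates both factors of $\mathbb P^1\times\Sigma$. It gives a nonconstant holomorphic map $\mathbb P^1\to\mathrm{Sym}^{d'}\Sigma$, contrary to (G2).

If $\kappa>0$, project the intersection of $C'$ with the section at infinity to a divisor $\mathsf D$ of degree $d'$ on $\Sigma$. Let $h(w)$ be the sum of the $k$ values of $z$ on $C'$ over $w$. Locally, $h-kf$ is meromorphic with poles bounded by $\mathsf D$. For every holomorphic one-form $\varpi$ vanishing on $\mathsf D$, the form $h\varpi$ is smooth, and
$$0=\int_\Sigma d(h\varpi)=\frac{ik\kappa}2\int_\Sigma a_{t_0}\wedge\varpi.$$
This contradicts (9). ∎

### 7.2. Stability of the differential

Each $J$-current $C\sqcup\mathcal T$ counted by $\partial$ persists to a $J_n$-current. It is unique modulo translation among nearby currents of this form, because $C$ is regular. We must show that there are no others for large $n$. This is the compactness argument of [H2, §5.3], applied along $J_n\to J$. We recall its steps.

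Let $C_n\sqcup\mathcal T_n$ be $J_n$-currents with $I=1$ and fixed admissible ends. Their $\omega$-area is fixed, by monotonicity. By compactness for currents, we may assume that $\mathcal T_n$ and $[C_n]$ are constant. The ends of $C_n$ satisfy Hutchings's partition conditions, so the Fredholm index formula fixes the genus. A subsequence therefore converges to a $J$-holomorphic building.

No component covers a fiber. For $2d<g$ this is Lemma 11. For $d\ge g$, add $\mathcal T_n$ to every level; a fiber would then make the total index $I$ at least two.

By Fact 1 and additivity, exactly one component is nontrivial, and it is an embedded curve $C$ of index one. All other components are constant or are branched covers of trivial cylinders.

Such covers have nonnegative Fredholm index. Additivity of the Fredholm index therefore excludes nodes and forces the covers to have index zero. The partition conditions exclude nontrivial index-zero covers at the top and bottom levels. Thus the building consists of $C$ alone, and $C_n$ is the deformation of $C$ found above.

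So the Lee–Taubes differential for $J_n$ equals $\partial$ when $n$ is large. Theorem A gives $HF\cong HP$, and [LT, Theorem 1.1] gives $HP\cong HM$. ∎
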